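\documentclass[11pt,a4paper,leqno]{article}
\usepackage[DIV=11]{typearea}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
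\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathsf U}
\newcommand{\ee}{\mathbf e}
\newcommand{\vp}{\varphi}

\title{Gross's conjecture for modular forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the formula conjectured by Gross for the Fourier coefficients of the lift to $G_2$ of an elliptic cusp form of level one, and we identify these coefficients with cycle integrals twisted by cubic characters. The lift is obtained by restricting the cubic theta function of $G_2$ from $\Q(\sqrt{-3})$ to $\Q$.
\end{abstract}

\section*{Introduction}

Let $G$ be the split group of type $G_2$ over $\Q$. A modular form of weight $k$ on $G$ is an automorphic form that generates the quaternionic discrete series $\pi_k$ of $G(\R)$. By \cite{GGS}, a cusp form $F$ of level one has Fourier coefficients $a_A(F)$ indexed by the integral binary cubic forms $A$ of discriminant $D>0$, that is, by totally real cubic rings. We call $A$ \emph{maximal} if its ring is the ring of integers of an \'etale cubic algebra $E$. In that case $D$ is the discriminant of $E$, and we let $V_E$ be the two-dimensional Artin representation with $\zeta_E(s)=\zeta(s)L(s,V_E)$.

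Let $f$ be a cuspidal Hecke eigenform of weight $2k$ for $\SL_2(\Z)$. Arthur's conjectures attach to $f$ a cuspidal eigenform $F_f$ on $G$, of weight $k$ and level one, with standard $L$-function
\[
L(s,\mathrm{Sym}^2f)\,L(s+\tfrac12,f)\,L(s-\tfrac12,f). \tag{1}
\]
In 2000 Gross conjectured (see \cite[Conjecture 1.1]{BHLS2}) that $F_f$ can be scaled so that
\[
a_A(F_f)^2=L(\tfrac12,f\otimes V_E)\,D^{k-1/2} \tag{2}
\]
for every maximal $A$. This is a cubic counterpart of Waldspurger's theorem on forms of half-integral weight. In this paper we construct $F_f$ and prove (2) for all $f$ and all totally real $E$. We also determine the square root. The algebra $E$ defines a character $\chi_A$, of order dividing $3$, of the class group of primitive binary quadratic forms $Q$ of discriminant $D$. We show that
\[
a_A(F_f)=\frac{(2\pi)^k}{\Gamma(k)}\sum_{[Q]}\chi_A(Q)\int_{C_Q}f(z)\,Q(z,1)^{k-1}\,dz, \tag{3}
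\]
where $C_Q$ is the geodesic of $Q$ on the modular curve. The precise statement is Theorem \ref{thm_main}. The proof uses neither the trace formula nor any case of Arthur's conjectures.

The form $F_f$ is non-zero exactly when one of the $L$-values in (2) is non-zero. This holds, for instance, if $L(\frac12,f)\neq0$. We do not prove that it holds for every $f$.

\smallskip

Little was known about (2). Gan and Gurevich \cite{GG} proposed a conjectural construction of $F_f$ when $L(\frac12,f)\ne0$. Pollack \cite{Po2} proved (2) when $f$ has weight $12$ and $E$ is not a field. Kim and Yamauchi \cite{KY} treated the same algebras for other $f$, assuming Arthur's conjecture. Baki\'c, Horawa, Li-Huerta and Sweeting \cite{BHLS1,BHLS2} proved an analogue of (2), with absolute values, for dihedral $f$ with $L(\frac12,f)\ne0$. They use the theta correspondence for $G_2\times\mathrm{PU}_3$, whose local theory is due to Baki\'c and Savin \cite{BS}. That construction requires $f$ to be dihedral, and a form of level one never is.

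\smallskip

We use a different theta function. Let $K=\Q(\sqrt{-3})$. The three-fold cover of $G(\A_K)$ has a minimal automorphic representation $\Pi$, found by Savin \cite{Sa} and by Ginzburg, Rallis and Soudry \cite{GRS}. The cover splits over $G(\A_\Q)$, so the functions in $\Pi$ restrict to automorphic functions on the linear group. The $A$-th Fourier coefficient of such a restriction is a sum, over $n\in\Q^\times$, of products of local integrals. At almost all primes these integrals are Sali\'e sums twisted by $\chi_A$; the reason is Cardano's formula. At the real place the Casimir operator acts on them as the Bessel operator in $n$. After projecting to weight $k$, we therefore find the first Fourier coefficient of the series $\sum_Q\chi_A(Q)Q(z,1)^{-k}$, which is the kernel for the right side of (3).

It remains to treat the bad primes, including the wild prime $3$, and to separate the eigenforms $f$. We do both without evaluating any ramified exponential sum. Second adjointness gives a family of vectors in $\Pi_p$ indexed by an integer. The two sides of the identity we want are linear recurrence sequences in that integer, and they agree when it is large. Hence they agree always.

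\smallskip

Several ideas come from earlier work. Tensor products of small representations were studied in \cite{DS}, and products of cubic theta functions appear in \cite{GJR}. Our exponential sum identity is a twisted form of one of Duke and Iwaniec \cite{DI}, which Mao and Rallis used for the cubic Shimura lift \cite{MR}. The treatment of the spherical vector follows \cite{KP}, and the use of second adjointness is modeled on \cite{SV}. Lemma \ref{lem_Jacquet} is due, at unramified primes, to Jiang and Rallis \cite{JR} and to Xiong \cite{Xi}, whose method we adapt.

\section{Preliminaries}

\subsection{The group $G_2$}

Let $\alpha$ and $\beta$ be the short and the long simple root, and let $\beta_0=3\alpha+2\beta$. We fix a Chevalley basis with
\[
[e_\alpha,e_\beta]=e_{\alpha+\beta},\quad [e_\alpha,e_{\alpha+\beta}]=2e_{2\alpha+\beta},\quad [e_\alpha,e_{2\alpha+\beta}]=3e_{3\alpha+\beta},\quad [e_{3\alpha+\beta},e_\beta]=e_{\beta_0}.
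\]
We write $x_\gamma(s)=\exp(se_\gamma)$, and $U_\gamma$ for the root group. Let $P=MN$ be the Heisenberg parabolic and $\bar P=M\bar N$ its opposite. The group $M\cong\GL_2$ contains $U_{\pm\alpha}$ and acts on the center $Z=U_{\beta_0}$ of $N$ by $\det$.

We identify a binary cubic form $A=(a,b,c,d)$ with the homomorphism $N\to\mathbb G_a$ that takes $x_{3\alpha+\beta}(1)$, $x_{2\alpha+\beta}(1)$, $x_{\alpha+\beta}(1)$, $x_\beta(1)$ to $a,b,c,d$. The group $M$ acts by $(A\cdot m)(u)=A(mum^{-1})$. A scalar $t$ sends $A$ to $tA$, and the discriminant $D=D(A)$ satisfies $D(A\cdot m)=\det(m)^2D(A)$. We put $H=b^2-3ac$. If $A$ is real and $D>0$, then $H>0$. Let $\A=\A_\Q$, let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$, and put $\psi_A=\psi\circ A$.

\subsection{Modular forms}\label{subs_mf}

The standard maximal compact subgroup of $G(\R)$ is $K_\infty=(\SU(2)\times\SU(2))/\mu_2$, where the first factor corresponds to a long root. We label its types by highest weights $(l,m)$, with $l+m$ even, and use the same coordinates for infinitesimal characters. Let $V_7$ be the seven-dimensional representation, let $\Omega$ be the Casimir element for its trace form, and put $\Delta=\Omega+9/4$. At the infinitesimal character $(\lambda_1,\lambda_2)$ it takes the value
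\[
\Delta(\lambda_1,\lambda_2)=(3\lambda_1^2+\lambda_2^2-1)/12 .
\]
The discrete series $\pi_k$ has lowest type $(2k,0)$ and infinitesimal character $(2k-1,1)$. Thus $\Delta$ acts on it by $\nu_k^2$, where $\nu_k=k-\frac12$.

The spin module for $G(\R)/K_\infty$ has halves $\mathbb S^+=(2,0)\oplus(0,4)$ and $\mathbb S^-=(1,3)$. Let $\sigma$ be an irreducible unitary representation of $G(\R)$. If $(l,m)$ occurs in $\sigma\otimes\mathbb S^\pm$, then $\Delta\le\Delta(l+1,m+1)$ on $\sigma$, by Parthasarathy's inequality. Equality holds exactly when the Dirac operator kills this type, and then $\sigma$ has infinitesimal character $(l+1,m+1)$ \cite{HP}. Moreover, if $\sigma$ contains $(2k,0)$ and has the infinitesimal character of $\pi_k$, then $\sigma\cong\pi_k$ \cite[Proposition 6.1]{VZ}. Taking $(l,m)=(2k-2,0)$, we get the following.

\begin{lem}\label{lem_top}
In a unitary representation of $G(\R)$ we have $\Delta\le\nu_k^2$ on the vectors of type $(2k,0)$. Such a vector has eigenvalue $\nu_k^2$ if and only if it lies in the $\pi_k$-isotypic part.
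\end{lem}

If $D>0$, the continuous $(N(\R),\psi_A)$-equivariant functionals on $\pi_k^\infty$ form a line \cite{Wa2}. It has a basis $W_A$ that is non-zero on the lowest type and satisfies
\begin{equation}\label{eq_W}
W_A(mv)=\det(m)^k\,|\det m|\,W_{A\cdot m}(v),\qquad m\in M(\R);
\end{equation}
see \cite{GGS,Po1}. A cusp form of weight $k$ is a $G(\R)$-map $F$ from $\pi_k^\infty$ to the cusp forms on $G(\Q)\backslash G(\A)$. Its coefficients are defined by
\[
\int_{N(\Q)\backslash N(\A)}F(v)(u)\,\psi_A(u)^{-1}du=a_A(F)\,W_A(v).
\]
It has level one if it is fixed by $G(\hat\Z)$. Every copy of $\pi_k$ in $L^2(G(\Q)\backslash G(\A))$ is cuspidal \cite{Wa1}.

\subsection{Cubic characters}\label{subs_chi}

Let $K=\Q(\delta)$, where $\delta^2=-27/4$. Let $A$ be maximal with $D>0$, and put $R=\Q[\rho]/(\rho^2-D)$. Assume that $a\ne0$. A translation and the scalar $a^{-1}$ take $A$ to $X^3+c_0X+d_0$, with $c_0=-H/3a^2$. By Cardano's formula this polynomial is solved by the cube roots of
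\[
z(\rho)=-\frac{d_0}2+\frac{\delta\rho}{27a^2}\in(R\otimes K)^\times,\qquad z(\rho)z(-\rho)=(-c_0/3)^3 .
\]
For an idele $r$ of $R$ we put $\chi_A(r)=\prod_w(r,z(\rho))_w$, a product of cubic Hilbert symbols over the places of $R\otimes K$. This character is trivial on $R^\times$ by reciprocity, and on $\A^\times$ because $z(\rho)z(-\rho)$ is a cube. By Kummer theory it cuts out the splitting field of $E$ over $R$, so $\Ind_R^\Q\chi_A=V_E$. By a theorem of Hasse \cite{Ha}, $\chi_A$ is a ring class character of exact conductor $\mathfrak f$, where $D=\mathrm{disc}(R)\,\mathfrak f^2$. If $E$ is not a field, then $\chi_A=1$. We also put $\chi_A=1$ when $a=0$.

\subsection{Cycle integrals}

We keep $A$ as above. The group $\PGL_2$ acts transitively on the binary quadratic forms $Q=[q_0,q_1,q_2]$ of discriminant $D$, by $Q\cdot g=\det(g)^{-1}Q\circ g$. Let $T$ be the stabilizer of $Q_0=[1,0,-D/4]$. We identify $T(\Q)$ with $R^\times/\Q^\times$ through the eigenvalue on the vector $(\rho/2,1)$. Then $\chi_A=\otimes_p\chi_p$ is a character of $T(\A)$, trivial on $T(\Q)T(\R)$.

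Let $\mathcal V_p$ be the representation of $\PGL_2(\Q_p)$ compactly induced from $\chi_p$. Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $g_0=u(D/2)$. Let $\Phi_p^\circ\in\mathcal V_p$ be the spherical vector supported on $T(\Q_p)g_0\PGL_2(\Z_p)$ with $\Phi_p^\circ(g_0)=1$. Its support corresponds to the primitive integral forms.

Let $\Phi=\otimes\Phi_p$, with $\Phi_p=\Phi_p^\circ$ for almost all $p$. For $Q=Q_0\cdot\gamma$ with $\gamma\in\PGL_2(\Q)$, put $\Phi(Q)=\prod_p\Phi_p(\gamma)$. For $\Phi^\circ=\otimes\Phi^\circ_p$ and $Q$ primitive, this is the class group character $\chi_A(Q)$ of the introduction. The series
\[
f_\Phi(z)=\sum_Q\Phi(Q)\,Q(z,1)^{-k}
\]
is a cusp form of weight $2k$, and $\Phi\mapsto f_\Phi$ commutes with the action of $\PGL_2(\Q_p)$ for all $p$. We write $f_A=f_{\Phi^\circ}$; it has level one. Put
\begin{align*}
O(\Phi_p,n)&=\int_{\Q_p}\Phi_p(\diag(n,1)u(x))\,\psi(-x)\,dx,\\
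j_k(A,n)&=D^{\nu_k/2}\sgn(n)^k\,|n|^{-1/2}J_{\nu_k}(\pi\sqrt D/|n|),
\end{align*}
where $J_\nu$ is the Bessel function. Suppose that some $\Phi_p$ is supported on forms with $q_0\ne0$. Grouping the forms by $n=q_0$ and integrating $(nz^2-D/4n)^{-k}e^{-2\pi iz}$ along a horizontal line, as in \cite{Ko}, gives the first Fourier coefficient:
\begin{equation}\label{eq_c1}
C_k\,D^{\nu_k}\,c_1(f_\Phi)=\sum_{n\in\Q^\times}j_k(A,n)\prod_pO(\Phi_p,n).
\end{equation}
Here and below, $C_k$ and $C_k'$ are non-zero constants that depend only on $k$.

Let $C_Q$ be the geodesic from $(-q_1+\sqrt D)/2q_0$ to $(-q_1-\sqrt D)/2q_0$, defined by continuity if $q_0=0$, and taken modulo the stabilizer of $Q$ in $\SL_2(\Z)$. For a normalized eigenform $f\in S_{2k}(\SL_2(\Z))$ put
\[
r_Q(f)=\int_{C_Q}f(z)Q(z,1)^{k-1}dz,\qquad P_A(f)=\frac{(2\pi)^k}{\Gamma(k)}\sum_{[Q]}\chi_A(Q)\,r_Q(f),
\]
where the sum is over the $\SL_2(\Z)$-classes of primitive forms.

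\begin{prop}\label{prop_Wald}
The number $P_A(f)$ is real, $D^{\nu_k}\langle f_A,f\rangle=C_k'P_A(f)$, and
\[
P_A(f)^2=L(\tfrac12,f\otimes V_E)\,D^{k-1/2}.
\]
\end{prop}

\begin{proof}
Let $Q'=[q_0,-q_1,q_2]$. Then $\overline{r_Q(f)}=r_{Q'}(f)$ and $r_{-Q}(f)=(-1)^kr_Q(f)$, while $\chi_A(Q')=\chi_A(-Q)=\overline{\chi_A(Q)}$. So $P_A(f)$ is real, and replacing $\chi_A$ by its inverse multiplies it by $(-1)^k$. The second assertion is now the usual unfolding of the Petersson product \cite{Ko}.

If $D$ is not a square, the value of $|P_A(f)|^2$ is Waldspurger's formula. The explicit form is \cite[Theorem 6.3.1]{Pop} for $\mathfrak f=1$, and \cite{CST} for any conductor. If $D=\mathfrak f^2$, the classes are $[0,\mathfrak f,q]$ with $q\in(\Z/\mathfrak f)^\times$, and $\chi_A$ is a primitive Dirichlet character $\chi(q)$. Termwise integration gives $|P_A(f)|=\mathfrak f^{k-1/2}|L(\frac12,f\otimes\chi)|$.
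\end{proof}

\section{The cubic theta representation}

\subsection{A model}

Define a character of $\A_K/K$ by $\Psi(u+v\delta)=\psi(v)$ for $u,v\in\A$. Let $\tilde G$ be the three-fold cover of $G(\A_K)$. The group $G(K)$, the unipotent subgroups and $P^{\der}=\SL_2\ltimes N$ lift to it canonically. Let $\mathsf w=w_\beta(1)$ and $h(u)=h_\beta(u)$ be Steinberg's elements. Then $h(y)h(u)=(y,u)h(yu)$, and this fixes our convention for the cubic Hilbert symbol. Let $\omega_\Psi$ be the Weil representation of $P^{\der}$ with central character $\Psi$.

\begin{thm}[\cite{Sa,GRS}]\label{thm_GRS}
The Borel Eisenstein series on $\tilde G$ has a non-zero, square-integrable residue at the point $\lambda$ with $\langle\lambda,\alpha^\vee\rangle=1$ and $\langle\lambda,\beta^\vee\rangle=\frac13$. The only exponent of the residue along the Borel subgroup is $-\lambda$. If $\Pi=\otimes\Pi_w$ is an irreducible summand of the residue, then $(\Pi_w)_{Z,\Psi}\cong\omega_\Psi$ as a representation of $P^{\der}(K_w)$ for almost all $w$.
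\end{thm}

We fix such a $\Pi$, and write $\theta_\vp$ for the function attached to a smooth vector $\vp$. We need Savin's model at all places, so we include the argument.

\begin{prop}\label{prop_model}
For every place $w$, the Hilbert completion of $\Pi_w$ is the space of square-integrable functions $\vp(y,x,t)$ on $K_w^\times\times K_w^2$, for the additive measure. The elements $x_{\beta_0}(s)$, $x_{3\alpha+\beta}(s)$, $x_{2\alpha+\beta}(s)$ multiply $\vp$ by $\Psi(sy)$, $\Psi(sx)$, $\Psi(3st)$, and
\begin{align*}
x_{\alpha+\beta}(s)\vp(y,x,t)&=\vp(y,x,t+sy),\\
x_\beta(s)\vp(y,x,t)&=\vp(y,x-sy,t),\\
x_\alpha(s)\vp(y,x,t)&=\Psi\big((t^3-(t+sx)^3)/xy\big)\,\vp(y,x,t+sx),\\
h(u)\vp(y,x,t)&=(y,u)\,\vp(uy,x/u,t).
\end{align*}
The action of $\mathsf w$ is determined by
\begin{equation}\label{eq_w}
\vp(y,x,t)=(y,x)\,\Psi(t^3/xy)\,(\mathsf w\vp)(-x,y,t).
\end{equation}
The space $\Pi_w$ contains $C_c^\infty(K_w^\times\times K_w^2)$. Every continuous $N(K_w)$-map $\Pi_w\to\omega_\Psi$ is a multiple of $\vp\mapsto\vp(1,\cdot,\cdot)$.
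\end{prop}

\begin{proof}
By the Howe--Moore theorem and Mackey theory, the restriction of the completion to $P$ is induced from a representation $\omega_\Psi\otimes\tau$ of $P^{\der}$, where $\tau$ is a unitary representation of $\SL_2(K_w)$.

The Fourier--Jacobi coefficients of $\theta_\vp$ along $(Z,\Psi)$ are invariant under $\SL_2$ at almost all places. By strong approximation they are constant. So the $(Z,\Psi)$-coefficient factors through a $P^{\der}(\A_K)$-map $\Pi\to\omega_\Psi$. If all translates of this map by $P(\A_K)$ kill $\vp$, then $\theta_{z\vp-\vp}$ vanishes on $P(\A_K)$ for all $z\in Z(\A_K)$. As $G(K)P(\A_K)$ is dense in $G(\A_K)$, the vector $\vp$ is fixed by $Z(\A_K)$, so it is zero. Thus the invariant functionals separate the vectors of $\tau$, and $\SL_2(K_w)$ acts trivially on $\tau$. This gives the formulas for $P$, on functions with values in $\tau$.

The other standard maximal parabolic $P'$ normalizes the abelian group $U_{\beta_0}U_{3\alpha+\beta}U_{2\alpha+\beta}$, and is transitive on its characters $(y,x,t)$ with $(y,x)\ne0$. So the restriction to $P'$ is induced from a representation, on the space of $\tau$, of the stabilizer of $(1,0,0)$. This stabilizer is generated by the abelian group, $U_\alpha$, the torus $\alpha^\vee$ and $U_{-\beta}$. The first three act by scalars. Since the torus scales $U_{-\beta}$, the group $U_{-\beta}$ acts trivially. Hence all operators on $\tau$ commute with both $P$ and $P'$, and $\dim\tau=1$.

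In particular $\vp\mapsto\vp(1,0,0)$ is invariant under $U_{-\beta}$. For $s=-x/y$ we have $\vp(y,x,0)=(h(y)x_\beta(s)\vp)(1,0,0)$, and Steinberg's relations give
\[
h(y)x_\beta(s)\in U_{-\beta}\cdot(y,x)\,h(-x)\,x_\beta(y/x)\,\mathsf w .
\]
This proves \eqref{eq_w} for $t=0$. The general case follows by applying it to $x_\alpha(t/x)\vp$, because $\mathsf w$ conjugates $U_\alpha$ to $U_{\alpha+\beta}$ and centralizes $U_{2\alpha+\beta}$.

At a finite place, $C_c^\infty$ is the kernel of $\Pi_w\to(\Pi_w)_Z$. At the complex place the Lie algebra acts by differential operators, so $C_c^\infty$ lies in the domains of all their adjoints and consists of smooth vectors. Finally, convolution along $Z$ shows that an $N$-map to $\omega_\Psi$ is determined on vectors with compact support in $y$. There the last assertion is the Stone--von Neumann theorem.
\end{proof}

\subsection{Restriction to $G(\A)$}

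For a place $v$ of $\Q$ put $K_v=K\otimes\Q_v$ and $\Pi_v=\otimes_{w|v}\Pi_w$, and let $(\cdot,\cdot)_v$ be the product of the symbols at $w|v$. Let $\Pi_v^c=C_c^\infty(K_v^\times\times K_v^2)\subset\Pi_v$. Conjugation in $K$ inverts the cube roots of unity, so $(\cdot,\cdot)_v$ is trivial on $\Q_v^\times\times\Q_v^\times$. By Steinberg's presentation, the lifts of the root groups then split the cover over $G(\A)$, compatibly with the splitting over $G(\Q)$.

Let $\Theta_\vp$ be the restriction of $\theta_\vp$ to $G(\Q)\backslash G(\A)$. The half sum of the positive roots is $5\alpha+3\beta=\lambda+\frac23\beta_0$. By Theorem \ref{thm_GRS} and \cite[I.4.1]{MW}, $\Theta_\vp$ is therefore $O(|\beta_0|_\A^{4/3+\epsilon})$ on a Siegel set. Since $\frac43\beta_0-(5\alpha+3\beta)=-\alpha-\frac13\beta$, we get a continuous $G(\A)$-map
\[
\Theta:\Pi\longrightarrow L^2(G(\Q)\backslash G(\A)).
\]

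For $\vp\in\Pi_v$, a form $A$ over $\Q_v$ and $n\in\Q_v^\times$, define
\begin{equation}\label{eq_hat}
\hat\vp(A,n)=|n|^{-1}\int_{\Q_v^2}\vp\Big(n,\ \xi+a\delta,\ \eta+\frac{b\delta}3\Big)\,\psi\Big(\frac{d\xi-c\eta}n\Big)\,d\xi\,d\eta .
\end{equation}
For $u\in N(\Q_v)$ and $m\in M(\Q_v)$ we have
\begin{equation}\label{eq_equiv}
\widehat{u\vp}(A,n)=\psi_A(u)\,\hat\vp(A,n),\qquad \widehat{m\vp}(A,n)=|\det m|^2\,\hat\vp(A\cdot m,\ n\det m).
\end{equation}
For $u$ and for $m=h(t)$ this is a substitution. For $m\in\SL_2(\Q_v)$, note that $N(\Q_v)$ is Lagrangian for $\Psi$. Hence $\vp\mapsto\hat\vp(0,1)$ is, up to scalars, the only functional that is invariant under $N(\Q_v)$ and transforms by $\Psi$ under $Z(K_v)$. So it is $\SL_2(\Q_v)$-invariant. The functional $\hat\vp(A,1)$ is its translate by $\exp(\delta A^*)$, where $A\mapsto A^*$ is the $\SL_2$-equivariant identification of forms with $N/Z$. This gives \eqref{eq_equiv}.

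\begin{lem}\label{lem_Fourier}
The map $\vp\mapsto\theta_\vp$ can be scaled so that, whenever $\vp=\otimes\vp_v$ and $\vp_p\in\Pi_p^c$ for some prime $p$,
\[
\int_{N(\Q)\backslash N(\A)}\Theta_\vp(u)\,\psi_A(u)^{-1}du=\sum_{n\in\Q^\times}\prod_v\hat\vp_v(A,n).
\]
\end{lem}

\begin{proof}
Expand along $Z(\A_K)/Z(K)Z(\A)$, whose characters are $\Psi(n\,\cdot)$ with $n\in\Q$. The term $n=0$ vanishes because $\Pi_p^c$ has no $Z(K_p)$-invariant functionals. By local uniqueness, the term $(A,n)=(0,1)$ is a constant multiple of $\prod_v\hat\vp_v(0,1)$. All the other terms, global and local, are its translates by the same elements of $P(K)$. The constant is non-zero because these translates determine the $(Z,\Psi)$-coefficient.
\end{proof}

\subsection{The phase}

Let $A=X^3+cX+d$, with $c\ne0$ and $D=-4c^3-27d^2\ne0$. Substituting \eqref{eq_w} in \eqref{eq_hat} gives
\begin{equation}\label{eq_osc}
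\hat\vp(A,n)=|n|^{-1}\int_{\Q_v^2}(n,\xi+\delta)_v\,(\mathsf w\vp)(-\xi-\delta,n,\eta)\ \psi\Big(\frac{\phi(\xi,\eta)}n\Big)\,d\xi\,d\eta,
\end{equation}
where
\[
\phi(\xi,\eta)=-\frac{\eta^3}{\mathrm N}-c\eta+d\xi,\qquad \mathrm N=\xi^2+\frac{27}4 .
\]

\begin{lem}\label{lem_phase}
Over any field of characteristic other than $2$ and $3$, the critical points of $\phi$ are $(\xi,\eta)=(-27d/2\rho,\ 3c^2/\rho)$ with $\rho^2=D$. At such a point $\phi=\rho/2$, $\xi+\delta=27z(\rho)/\rho$, and the Hessian is a hyperbolic plane.
\end{lem}

\begin{proof}
The critical equations are $3\eta^2=-c\mathrm N$ and $2\xi\eta^3=-d\mathrm N^2$. They give $\xi=-9d\eta/2c^2$, and then $D\eta^2=9c^4$. The value is $-\frac23c\eta+d\xi=D/2\rho$. The Hessian determinant is $-12\eta^4(\mathrm N-\xi^2)/\mathrm N^4=-(9\eta^2/\mathrm N^2)^2$.
\end{proof}

\section{Unramified primes}

Let $S_0$ be a finite set of primes, containing $2$ and $3$, outside which $\Pi_p$ has a spherical vector $\vp_p^\circ$ with $\vp_p^\circ(1,0,0)=1$.

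\begin{prop}\label{prop_FL}
Let $A$ be maximal with $D>0$ and $a\neq0$. Let $p\notin S_0$ be prime to $aHD$. Then $\hat\vp_p^\circ(A,n)=O(\Phi_p^\circ,n)$ for all $n\in\Q_p^\times$.
\end{prop}

We show that both sides are $0$ if $\val(n)<0$, are $1$ if $\val(n)=0$, and otherwise equal
\begin{equation}\label{eq_Salie}
\sum_{\rho\in\Z_p,\ \rho^2=D}(n,z(\rho))_p\,\psi(\rho/2n).
\end{equation}

For the orbital integral the first two cases are clear. Let $\val(n)>0$. The form $Q_0\cdot\diag(n,1)u(x)$ is integral exactly when $x\in-\rho/2n+\Z_p$ for some $\rho$ as in \eqref{eq_Salie}. Then $\diag(n,1)u(x)\in t\,\PGL_2(\Z_p)$, where $t\in T(\Q_p)$ has eigenvalues $n$ and $1$ on $(\rho/2,1)$ and $(-\rho/2,1)$. Since $\chi_p(t)=(n,z(\rho))_p$, we get \eqref{eq_Salie}.

Now consider $\vp=\vp_p^\circ$, and put $\mathcal O=\mathcal O_K\otimes\Z_p$. By \eqref{eq_equiv} we may assume that $A=X^3+cX+d$, where $c$ and $D$ are units. By $N(\mathcal O)$-invariance, $\vp$ is supported on $\mathcal O^3$, and $\vp(y,\cdot,\cdot)$ is periodic modulo $y$. So it is the characteristic function of $\mathcal O^2$ when $y$ is a unit. This settles $\val(n)\le0$. By \eqref{eq_w} it also gives
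\begin{equation}\label{eq_sph}
\vp(n,x,t)=(n,x)_p\,\Psi(t^3/xn),\qquad x\in\mathcal O^\times,\ t\in\mathcal O,\ n\in\Z_p .
\end{equation}

If $p$ is inert, $x=\xi+\delta$ is a unit for all $\xi\in\Z_p$. If $p$ is split, we write $x=(x',x'')$ and $\vp=\vp'\otimes\vp''$. One of the two components of $\xi+\delta$ may be divisible by $p$. We call such $\xi$ \emph{singular}, and by symmetry we treat only $x'\in p\Z_p$. Invariance under $x_\alpha(n/p)$ shows that
\begin{equation}\label{eq_supp}
\vp'(n,x',t)=0\quad\text{if } n,x'\in p\Z_p\text{ and } t\notin p\Z_p .
\end{equation}

\subsection{The case $\val(n)\ge2$}

Consider the non-singular residue discs in \eqref{eq_osc}. On each of them the symbol is constant. By stationary phase, a disc without a critical point contributes $0$. By Lemma \ref{lem_phase}, on the remaining discs $\phi=\rho/2+uv$ in suitable coordinates $(u,v)\in(p\Z_p)^2$, and the integral of $\psi(uv/n)$ is $|n|$. These discs contribute exactly \eqref{eq_Salie}.

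It remains to see that the singular $\xi$ contribute nothing. The four elements $x_\gamma(1/p)$, with $U_\gamma\subset N$ and $\gamma\ne\beta_0$, act on the $N(\Z_p)$-fixed functions on the slice $y=n$ by commuting operators of order $p$. Their joint eigenvalues are binary cubic forms $B$ over $\FF_p$. The set of $B$ that occur in $\vp'(n,\cdot,\cdot)$ is stable under $\SL_2(\FF_p)$. By \eqref{eq_supp}, if the first coefficient of such a $B$ vanishes, so does the second. Thus no such $B$ has a simple root in $\mathbb P^1(\FF_p)$. So if the first coefficient vanishes, the third vanishes too.

This means that $\vp'(n,x',\eta)$ is invariant under $\eta\mapsto\eta+n/p$ when $x'\in p\Z_p$. It is supported on $\eta\in p\Z_p$, where $\vp''(n,x'',\eta)$ has the same invariance by \eqref{eq_sph}. Since $c$ is a unit, the integral against $\psi(-c\eta/n)$ is zero.

\subsection{The case $\val(n)=1$}

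Put $\FF=\mathcal O/p\mathcal O$ and $e(u)=\psi(u/n)$. The character $\chi=(n,\cdot)_p$ of $\FF^\times$ has order $3$ and is trivial on $\FF_p^\times$.

\begin{lem}\label{lem_Cardano}
For $c_1\in\FF_p^\times$ and $d_1\in\FF_p$, the number of roots of $X^3+c_1X+d_1$ in $\FF_p$ is $1+\sum\chi(z)$. The sum is over $z\in\FF$ with $\Tr z=-d_1$ and $\Nm z=(-c_1/3)^3$.
\end{lem}

\begin{proof}
These $z$ are the elements $-d_1/2+\delta\rho/27$, where $\rho\in\FF_p$ and $\rho^2$ is the discriminant. If the discriminant is a non-square, there is one root and no $z$. If it is zero, there are two roots and one $z$, which lies in $\FF_p$. Otherwise there are three roots or none, and the sum is $\chi(z)+\chi(z)^{-1}$.

In this last case $\chi(z)=1$ if and only if $z$ is a cube, because $\Nm z$ is a cube. If $z=u^3$, we can arrange that $\Nm u=-c_1/3$, and then $\Tr u$ is a root. Conversely, if there are three roots, then $z$ is the cube of a Lagrange resolvent.
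\end{proof}

We have $\hat\vp(A,n)=p^{-1}\sum_{\xi}\Sigma(\xi)e(d\xi)$, where $\Sigma(\xi)=\sum_\eta\vp(n,\xi+\delta,\eta)e(-c\eta)$ and both sums are over $\FF_p$. Put $x=\xi+\delta$. We claim that
\begin{equation}\label{eq_Kl}
\Sigma(\xi)=\sum_{\Nm z=-c^3/27}\chi(z)\,e(\Tr z\bar x).
\end{equation}
Granting this, the sum over $\xi$ forces $\Tr z=-d$, that is, $z=z(\rho)$. Since $\Tr(-\delta z(\rho))=\rho/2$, we get \eqref{eq_Salie}.

Let $\xi$ be non-singular. By \eqref{eq_sph}, $\Sigma(\xi)=\chi(x)\sum_\eta e(-\eta^3/\mathrm N-c\eta)$. The phase takes the value $s$ at the roots of $\eta^3+c\mathrm N\eta+s\mathrm N$. We count these by Lemma \ref{lem_Cardano} and divide $z$ by $-\mathrm N$. This gives
\[
\sum_\eta e(-\eta^3/\mathrm N-c\eta)=\sum_{\Nm z=-c^3\mathrm N/27}\chi(z)\,e(\Tr z).
\]
Replacing $z$ by $z\bar x$ proves \eqref{eq_Kl}.

Now let $x'=0$ in $\FF_p$, so that $x''=-2\delta'$. Write $\chi(z)=\chi_0(z'/z'')$ and $\mathcal G=\sum_u\bar\chi_0(u)e(u)$. If $\Nm z$ is a cube, then $\chi(z)=\bar\chi_0(z')$. So the right side of \eqref{eq_Kl} is $\chi_0(x'')\mathcal G$. By \eqref{eq_supp}, the left side is $\bar\chi_0(x'')\vp'(n,0,0)$.

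The Weyl element of $M(\Z_p)$ acts as a Fourier transform and fixes $\vp'$. Applied to \eqref{eq_supp}, it shows that $\sum_{u,t}\vp'(n,u,t)e(t)=0$. For $u\ne0$ we have $\vp'(n,u,t)=\chi_0(u)e(t^3/2\delta'u)$. The sum of these values over $u$ is $0$ if $t=0$, and $\bar\chi_0(2\delta')\mathcal G$ otherwise. Hence $\vp'(n,0,0)=\bar\chi_0(x'')\mathcal G$, and \eqref{eq_Kl} follows because $\bar\chi_0^2=\chi_0$. This proves Proposition \ref{prop_FL}. \qed

\section{Arbitrary primes}

In this section $p$ is any prime, and we write $G$, $N$, \dots\ for the groups of $\Q_p$-points. For maximal $A$ write $L_p(s,V_E)=\mathcal E_p(p^{-s})^{-1}$. The polynomial $\mathcal E_p(Y)$ is one of
\begin{equation}\label{eq_Euler}
(1-Y)^2,\qquad 1+Y+Y^2,\qquad 1-Y^2,\qquad 1-Y,\qquad 1 .
\end{equation}

\subsection{Jacquet integrals}

Let $I(s)$ be the space of smooth functions on $G$ with $\mathsf f(\bar umg)=|\det m|^{-s-1}\mathsf f(g)$ for $\bar u\in\bar N$ and $m\in M$. Let $\mathsf f^\circ$ be the spherical vector with $\mathsf f^\circ(1)=1$. For large $s$ put $\mathcal J_A(\mathsf f)=\int_N\mathsf f(u)\psi_A(u)^{-1}du$.

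\begin{lem}\label{lem_Jacquet}
Let $A$ be maximal and $Y=p^{-s}$. Then $\mathcal J_A(\mathsf f^\circ)$ is equal to the polynomial
\[
\mathcal J_p(Y)=(1-Y/p)(1-Y^2)(1-Y^3)\,\mathcal E_p(Y)^{-1}.
\]
\end{lem}

\begin{proof}
We use the dual pair $G\times\PGL_3$ and the minimal representation $\Pi'$ of the split adjoint group of type $E_6$. Let $\mathcal C$ be the cone of rank one elements $\xi=(a,x,y,d)$ in $\Q_p\oplus M_3\oplus M_3\oplus\Q_p$. For $a\ne0$ it is given by $x^\#=ay$ and $\det x=a^2d$. Put $A(\xi)=(a,\Tr x,\Tr y,d)$. We need the following facts from \cite{MS,SW}.
\begin{itemize}
\item The space $\Pi'_Z$ is a space of functions $\vp$ on $\mathcal C$ which have bounded support and are $O(\|\xi\|^{-1})$. It contains $C_c^\infty(\mathcal C)$, and $N$ acts trivially on the quotient.
\item The group $N$ acts by $\psi_{A(\xi)}$, the group $\PGL_3$ by conjugation, and $M$ by $m\vp(\xi)=|\det m|^2\vp(\xi\cdot m)$.
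\item The spherical vector is $\sum p^j$, summed over the $j\ge0$ for which $p^{-j}\xi$ is integral.
\end{itemize}

For any $A$, let $\mathcal O_A$ be the cubic ring with basis $1,\omega_1,\omega_2$ and relations
\[
\omega_1\omega_2=-ad,\qquad\omega_1^2=-ac+b\omega_1-a\omega_2,\qquad\omega_2^2=-bd+d\omega_1-c\omega_2 .
\]
In the regular representation, $\xi_A=(a,\omega_1,-\omega_2,d)$ is a point of $\mathcal C$ over $A$. It depends continuously on $A$, also at $A=0$. Let $e_1$ be the first basis vector. For $v\in C_c^\infty(\Q_p^3)$ put
\[
\ell_A(\vp\otimes v)=\int_{\GL_3}\vp(g\xi_Ag^{-1})\,v(ge_1)\,|\det g|^s\,dg .
\]
The columns of $g$ are obtained by applying $1$ and the $g\omega_ig^{-1}$ to $ge_1$. So $g$ is bounded on the support of the integrand, and $|\det g|\ll\|g\xi_Ag^{-1}\|^2$. For large $s$ the integrand is therefore dominated, uniformly for bounded $A$.

The functional $\ell_A$ is $\psi_A$-equivariant. A change of the basis $\omega_1,\omega_2$ shows that $\ell_A\circ m=|\det m|^{2-s}\ell_{A\cdot m}$ if $m$ is a scalar, and for all $m\in M$ if $A=0$. The functionals $\mathcal J_A$ obey the same rule. For large $s$, $I(s)$ is irreducible. By Frobenius reciprocity there is then a $G$-map $\mathsf T:\Pi'\otimes C_c^\infty(\Q_p^3)\to I(s)$ with $\ell_0=\mathcal J_0\circ\mathsf T$.

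Let $D\ne0$. The fiber of $\mathcal C$ over $A$ is one $\GL_3$-orbit, with stabilizer $E_p^\times$. So the functionals with the same equivariance as $\ell_A$ under $N\times\GL_3$ are the $E_p^\times$-eigendistributions on $E_p$ for a fixed character. These form a line, by Tate's thesis. Hence $\ell_A=C_A\,\mathcal J_A\circ\mathsf T$, and $C_{tA}=C_A$. Letting $t\to0$ gives $C_A=1$. Consequently
\[
\mathcal J_A(\mathsf f^\circ)/\mathcal J_0(\mathsf f^\circ)=\ell_A^\circ/\ell_0^\circ,
\]
where $\ell_A^\circ$ is the value of $\ell_A$ on the spherical data.

Now $\ell_A^\circ=\sum p^j[\Lambda:\mathcal O_A]^{-s}$. The sum is over the lattices $\Lambda\ni1$ in $\mathcal O_A\otimes\Q_p$ and the $j\ge0$ such that $p^{-j}\xi_A$ is integral on $\Lambda$. If $A$ is maximal, then $j=0$ and $\Lambda$ is a fractional ideal, so $\ell^\circ_A=\zeta_p(s)L_p(s,V_E)$. If $A=0$, the algebra is $\Q_p\oplus\Q_p^2$. A lattice is then given by its projection $p^{-i}\Z_p$ to $\Q_p$, by its intersection with $\Q_p^2$, which must contain $p^{-i-j}\Z_p^2$, and by one of $p^{2i}$ extensions. So
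\[
\ell_0^\circ=\zeta_p(3s-2)\,\zeta_p(2s-1)\,\zeta_p(s)\,\zeta_p(s-1).
\]
The lemma follows from the Gindikin--Karpelevich formula
\[
\mathcal J_0(\mathsf f^\circ)=\frac{\zeta_p(s-1)\,\zeta_p(2s-1)\,\zeta_p(3s-2)}{\zeta_p(s+1)\,\zeta_p(2s)\,\zeta_p(3s)} .\qedhere
\]
\end{proof}

\subsection{A family of vectors}

Let $\bar P^1\subset\bar P$ be the subgroup where $|\det|=1$, and put $\mathbb I_p=C_c^\infty(\bar P^1\backslash G)$. Choose $m_1\in M$ with $\det m_1=p$, and let $Y$ act by $(Y\mathsf f)(g)=p\,\mathsf f(m_1^{-1}g)$. Then $\mathbb I_p$ is a $\C[Y^{\pm1}]$-module, and its fiber at $Y=p^{-s}$ is $I(s)$. Let $\ee_p$ and $\ee_p^\circ$ be the characteristic functions of $\bar P^1N(\Z_p)$ and $\bar P^1G(\Z_p)$.

Let $A$ be integral with $D\ne0$. A point of $\bar P\backslash G$ outside the open cell is fixed by an $M$-conjugate of $U_{2\alpha+\beta}U_{3\alpha+\beta}$, and $\psi_A$ is non-trivial on such a group. So $(\mathbb I_p)_{N,\psi_A}$ is free over $\C[Y^{\pm1}]$, with basis $\ee_p$. By Lemma \ref{lem_Jacquet}, for maximal $A$ we have
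\begin{equation}\label{eq_sphI}
\ee_p^\circ=\mathcal J_p(Y)\,\ee_p\quad\text{in }(\mathbb I_p)_{N,\psi_A}.
\end{equation}
Let $\mathbf 1_r$ be the characteristic function of $p^r\Z_p^\times$.

\begin{lem}\label{lem_iota}
There is a $G$-map $\iota_p:\mathbb I_p\to\Pi_p$ with the following property. Let $A$ be integral, and let $r$ be large in terms of $A$. Then $\iota_p(Y^{-r}\ee_p)$ has the same image in $(\Pi_p)_{N,\psi_A}$ as a vector $\vp\in\Pi_p^c$ with $\hat\vp(A,\cdot)=\mathbf 1_{-r}$.
\end{lem}

\begin{proof}
As $\vp$ runs over $\Pi_p^c$, $\hat\vp$ runs over all locally constant, compactly supported functions of $(A,n)$. The map $\vp\mapsto\hat\vp(0,\cdot)$ identifies the submodule $(\Pi_p^c)_N$ of $(\Pi_p)_N$ with $C_c^\infty(\Q_p^\times)$. By \eqref{eq_equiv}, an element $m\in M$ sends $\mathbf 1_r$ to $|\det m|^2\mathbf 1_{r-\val\det m}$.

The $N$-coinvariants of the functions in $\mathbb I_p$ supported on the open cell have the basis $Y^r\ee_p$, and $M$ acts on this basis by the same rule. By Bernstein's second adjointness \cite{BK}, the $M$-map $Y^r\ee_p\mapsto\mathbf 1_r$ is induced by a $G$-map $\iota_p$.

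For $r\in\{0,1\}$ choose $\vp_r\in\Pi_p^c$ with $\hat\vp_r(B,\cdot)=\mathbf 1_r$ for all integral $B$. Then $\iota_p(Y^r\ee_p)-\vp_r$ is a finite sum of vectors $u\vp-\vp$ with $u\in N$. Its translate by the scalar $t=p^j\in M$ therefore vanishes in $(\Pi_p)_{N,\psi_A}$ for large $j$. But $tY^r\ee_p=|t|^4Y^{r-2j}\ee_p$ in $(\mathbb I_p)_{N,\psi_A}$, and $\widehat{t\vp_r}(A,\cdot)=|t|^4\mathbf 1_{r-2j}$.
\end{proof}

\subsection{The tree}

We need a parallel family in $\mathcal V_p$. The Iwahori-fixed vectors of $\mathcal V_p$ are functions on the oriented edges of the tree of $\PGL_2$, where $g$ gives the edge from $g\Z_p^2$ to $g\diag(1,p)\Z_p^2$. Let $\UU$ be the operator that sums over the $p$ edges preceding a given edge without backtracking. It is an invertible element of the Iwahori--Hecke algebra.

Say that the vertex $g\Z_p^2$ has level $r$ if $p^r(Q_0\cdot g)$ is primitive. The lowest level is $-\val\mathfrak f$. It is attained on an apartment, a vertex or an edge, according as $p$ is split, inert or ramified in $R$. The level rises by one with each step away from this set.

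For $r\ge0$ let $\Phi_{p,r}$ be the vector supported on the edges from level $r$ to level $r+1$, with value $1$ at $g_0\diag(1,p^r)$. Its support consists of the forms $Q$ such that $p^rQ$ is integral with unit first coefficient. These make up one orbit under the upper triangular subgroup of $\PGL_2(\Z_p)$. Hence
\begin{equation}\label{eq_Phir}
\Phi_{p,r}=\UU^r\Phi_{p,0},\qquad O(\Phi_{p,r},\cdot)=\mathbf 1_{-r}\qquad(r\ge1).
\end{equation}

\begin{lem}\label{lem_tree}
We have $\mathcal E_p(\UU^{-1})\,\Phi_p^\circ=(1-\UU^{-2})\,\Phi_{p,0}$.
\end{lem}

\begin{proof}
Write $\Phi_0=\Phi_{p,0}$ and $\Phi_p^\circ=\Phi_0+\Phi'$. Assume first that $p\nmid\mathfrak f$. If $p$ is inert in $R$, then $\Phi'=0$ and $\mathcal E_p=1-Y^2$. If $p$ is ramified, then $\chi_p=1$, $\UU\Phi'=\Phi_0$ and $\mathcal E_p=1-Y$. If $p$ is split, then $\Phi'=\Phi_++\Phi_-$, according to the direction along the apartment. Here $\UU\Phi_\pm=\zeta^{\pm1}(\Phi_\pm+\Phi_0)$, where $\mathcal E_p=(1-\zeta Y)(1-\zeta^{-1}Y)$. In each case the identity follows by substitution.

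If $p\mid\mathfrak f$, then $\mathcal E_p=1$ and $\Phi'$ is supported on the edges from level $0$ to level $-1$. Since $\chi_A$ has exact conductor $\mathfrak f$, the values of $\Phi'$ on the edges entering a given vertex sum to zero. So $\UU$ reverses these edges and changes the sign, and $\UU^2\Phi'=-\Phi_0$.
\end{proof}

\section{The real place}

Here $\Pi_\infty$ is a smooth representation of $G(\C)$. We let $\HH$ be its Hilbert completion, and $\HH^\infty$ the space of vectors that are smooth for $G(\R)$. The subspace $\Pi_\infty$ is dense in $\HH$ and invariant, so it is dense in $\HH^\infty$.

\subsection{The Bessel operator}

\begin{lem}\label{lem_germ}
Let $\vp\in\Pi_\infty$. As $|n|\to\infty$, $\hat\vp(A,n)$ and its derivatives decrease rapidly, with bounds continuous in $\vp$. If $D>0$, there are smooth functions $g_\pm$ on $\R$ such that
\begin{equation}\label{eq_germ}
\hat\vp(A,n)=e^{\pi i\sqrt D/n}g_+(n)+e^{-\pi i\sqrt D/n}g_-(n).
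\end{equation}
For some $\vp$ we have $g_+(0)\ne0$.
\end{lem}

\begin{proof}
By \eqref{eq_equiv}, $\hat\vp(A,\cdot)$ and its derivatives have moderate growth. An element of the Lie algebra of $Z(\C)$ multiplies $\hat\vp$ by $n$. This gives the first assertion.

For the rest we may take $A=X^3-X$ and use \eqref{eq_osc}. A smooth vector and all its derivatives decrease rapidly on $|y|\ge1$. Since $|\xi+\delta|>1$, the amplitude in \eqref{eq_osc} is a Schwartz function of $(n,\xi,\eta)\in\R^3$. The phase is rational, so away from its two critical points $|\nabla\phi|^{-1}$ has polynomial growth. Stationary phase now gives \eqref{eq_germ}. No factor $\sgn(n)$ appears, because the Hessian has signature zero. Finally, $g_+(0)$ is a non-zero multiple of a value of $\mathsf w\vp$.
\end{proof}

Put
\[
B_A=(n\partial_n+\tfrac12)^2+\pi^2D/n^2 .
\]
Let $\mathsf z$ be the element of the center of the enveloping algebra of $G(\R)$ whose value at the infinitesimal character $\lambda$ is $\prod_\gamma(\langle\lambda,\gamma^\vee\rangle-1)$. The product is over the six short roots.

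\begin{lem}\label{lem_Casimir}
For $\vp\in\Pi_\infty$ we have $\widehat{\Delta\vp}(A,\cdot)=B_A\hat\vp(A,\cdot)$ and $\widehat{\mathsf z\vp}=0$.
\end{lem}

\begin{proof}
Give weight $1$ to $y,x,t$ and their conjugates, and weight $0$ to all derivatives. By Proposition \ref{prop_model}, the Lie algebra acts by differential operators whose coefficients are polynomials in these variables and in $y^{-1},\bar y^{-1}$. They have weight at most $1$. Indeed, commutators preserve this property, and it holds for the generators: $e_{\pm\alpha}$ are quadratic in $x,t,y\partial_x,y\partial_t$ divided by $y$, while $e_{\pm\beta}$ are built from $y\partial_x$, $x\partial_y$ and $t^3/y^2$.

A central element commutes with $Z(\R)$, so it restricts to the slice $y\in\R$. It then acts on $\hat\vp$ by a differential operator with coefficients in $\C[A,n^{\pm1}]$. The transform \eqref{eq_hat} preserves weights if $a,b,c,d,n$ have weight $1$. The operator commutes with the action \eqref{eq_equiv} of $N(\R)$ and $M(\R)$, so it has the form
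\[
\sum_{j\ge0}(D/n^2)^j\,p_j(n\partial_n)
\]
with polynomials $p_j$. The function $g\mapsto\widehat{g\vp}(0,1)$ is left invariant under $P^{\der}(\R)$, and its value at $m$ is $|\det m|^2\hat\vp(0,\det m)$. Hence $p_0(\nu-\frac12)$ is the value of the central element at $(2\nu,1)$.

For $\Delta$ the weight is at most $2$, so the operator is $(n\partial_n+\frac12)^2+CD/n^2$ for a constant $C$. Apply it to \eqref{eq_germ} with $g_+(0)\ne0$. The result must be bounded near $n=0$, which forces $C=\pi^2$.

For $\mathsf z$ we have $p_0=0$. Let $j$ be minimal with $p_j\ne0$. The lowest term of the commutator with $B_A$ is
\[
(D/n^2)^j\,p_j(n\partial_n)\big((n\partial_n+\tfrac12-2j)^2-(n\partial_n+\tfrac12)^2\big)\neq0 .
\]
This is impossible, so all $p_j$ vanish.
\end{proof}

\subsection{Quaternionic discrete series}

Let $\SO(2)\subset K_\infty$ be the rotation group in the $\SL_2(\R)$ of the root $\beta$. By Proposition \ref{prop_model}, this $\SL_2$ acts on $|\vp|$ through its linear action on $(y,x)$. Use polar coordinates for the imaginary part of $(y,x)$, and Plancherel's theorem in \eqref{eq_hat}. For a suitable normalization of measures this gives
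\begin{equation}\label{eq_Planch}
\|\vp\|^2=\int_{\SO(2)}\int_{\R^4}\|\widehat{\kappa\vp}(A,\cdot)\|^2\,|a|\,dA\,d\kappa,
\end{equation}
where the inner norm is that of $L^2(\R,dn)$. In particular, $\mathsf z$ acts on $\HH^\infty$ by zero.

Averaging \eqref{eq_Planch} over $K_\infty$ replaces $\SO(2)$ by $K_\infty$, and $|a|$ by a function that is positive for $A\ne0$. Let $D\ne0$. Then the $M(\R)$-orbit of $A$ is open and the stabilizer is finite. By the Iwasawa decomposition, the integral of $\|\widehat{g\vp}(A,\cdot)\|^2$ over a compact subset of $G(\R)$ is therefore $O(\|\vp\|^2)$. By Sobolev's lemma, $\vp\mapsto\hat\vp(A,\cdot)$ extends to a continuous map $\HH^\infty\to L^2(\R)$. Formulas \eqref{eq_equiv} and \eqref{eq_Planch} and Lemma \ref{lem_Casimir} remain true on $\HH^\infty$.

\begin{lem}\label{lem_discrete}
The spectral subspace $\HH_+\subset\HH$ on which $\Delta\ge\nu_6^2$ is a sum of representations $\pi_k$. If $\vp\in\HH_+^\infty$ and $D<0$, then $\hat\vp(A,\cdot)=0$.
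\end{lem}

\begin{proof}
Let $D<0$. In the variable $\log|n|$, $-B_A$ is a Schr\"odinger operator with positive potential. So $B_A$ is essentially self-adjoint and non-positive. Let $\vp\in\HH^\infty$ have its $\Delta$-spectrum within $\epsilon$ of a number $\mu>\epsilon$. Then for all $j$
\[
\mu^j\|\hat\vp(A,\cdot)\|\le\|(B_A-\mu)^j\hat\vp(A,\cdot)\|\ll\epsilon^j .
\]
So $\hat\vp(A,\cdot)=0$. Such vectors span a dense subspace of $\HH_+^\infty$, which proves the second assertion.

We turn this into an inequality for $K_\infty$-types. Normalize the quadratic form on $V_7$ to have signature $(4,3)$. Let $v$ be a highest weight vector, and let $X_i$, $X^i$ be dual bases of the Lie algebra for the trace form. Put
\[
q=-\sum_{i,j}(X^iv,X^jv)\,X_iX_j .
\]
This element is fixed by the stabilizer of $v$, which contains $U_\alpha$ and $\SO(2)$. It has weight $4\alpha+2\beta$. So it is a combination of $e_{2\alpha+\beta}^2$, $e_{\alpha+\beta}e_{3\alpha+\beta}$ and $e_\alpha e_{\beta_0}$. The first coefficient is negative, because the zero weight space of $V_7$ is positive. By \eqref{eq_equiv} and $U_\alpha$-invariance, $q$ acts on $\hat\vp(A,\cdot)$ by a positive multiple of $H=b^2-3ac$. Since $H>0$ when $D>0$, \eqref{eq_Planch} shows that $q\ge0$ on $\HH_+^\infty$.

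Now average $q$ over $K_\infty$. Write $V_7=V_4\oplus V_3$ under $K_\infty$. The average of $-(Xv,X'v)$ is a positive multiple of $\frac14\operatorname{tr}_4(XX')-\frac13\operatorname{tr}_3(XX')$, where $\operatorname{tr}_i$ is the trace of the diagonal block on $V_i$. On the long $\mathfrak{su}(2)$, the short $\mathfrak{su}(2)$ and the non-compact part, the ratio $\operatorname{tr}_4:\operatorname{tr}_3$ is $1:0$, $1:2$ and $1:1$. Let $\Omega=\Omega_1+\Omega_2+\Omega_3$ be the corresponding decomposition. We get
\[
\tfrac14\Omega_1-\tfrac5{36}\Omega_2-\tfrac1{24}\Omega_3\ge0,\qquad\text{that is,}\qquad 21\Omega_1-7\Omega_2\ge3\Omega .
\]
On the type $(l,m)$ we have $\Omega_1=l(l+2)/4$ and $\Omega_2\ge0$. On $\HH_+$ we have $\Omega\ge28$. Hence every type of $\HH_+$ has $l(l+2)\geq16$, that is, $l\ge4$.

Decompose $\HH_+$ as a direct integral of irreducible representations $\sigma$. Almost every $\sigma$ has only such types and is killed by $\mathsf z$. Choose a type $(l,m)$ of $\sigma$ with $l$ minimal. Then $(l-2,m)$ occurs in $\sigma\otimes\mathbb S^+$ but not in $\sigma\otimes\mathbb S^-$, so the Dirac operator kills it. Thus $\sigma$ has infinitesimal character $(l-1,m+1)$. If $m\ge3$, Parthasarathy's inequality for $(l-1,m-3)$ reads $m\le l$. So $m\le l$ in all cases.

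The coroots of the short roots take, up to sign, the values $m+1$ and $\frac12(3(l-1)\pm(m+1))$ on this infinitesimal character. The last two are at least $2$. Since $\mathsf z$ kills $\sigma$, we must have $m=0$. By \S\ref{subs_mf}, $\sigma\cong\pi_{l/2}$.
\end{proof}

\begin{lem}\label{lem_occurs}
Every $\pi_k$ with $k\ge6$ occurs in $\HH$. Any embedding $\epsilon:\pi_k\to\HH$ can be scaled so that $\widehat{\epsilon(v)}(A,n)=W_A(v)\,j_k(A,n)$ whenever $D>0$.
\end{lem}

\begin{proof}
Let $D>0$. The function $j=j_k(A,\cdot)$ lies in $L^2(\R)$ and satisfies $B_Aj=\nu_k^2j$. It has the form \eqref{eq_germ}, by the elementary formula for Bessel functions of half-integral order. For two functions $u_1,u_2$ of that form, the Wronskian $n^2(u_1'u_2-u_1u_2')$ has the same limit as $n\to0^+$ and as $n\to0^-$. Integration by parts therefore shows that
\[
\lambda_A(\vp)=\|j\|^{-1}\int_\R\hat\vp(A,n)\,j(n)\,dn
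\]
satisfies $\lambda_A(\Delta\vp)=\nu_k^2\lambda_A(\vp)$ for $\vp\in\Pi_\infty$. It is non-zero on $\Pi_\infty^c$. By \eqref{eq_Planch}, the form
\[
\int_{\SO(2)}\int_{D>0}\lambda_A(\kappa\vp)\,\overline{\lambda_A(\kappa\vp')}\,|a|\,dA\,d\kappa
\]
defines a non-zero bounded self-adjoint operator on $\HH$. Its range lies in the $\nu_k^2$-eigenspace of $\Delta$. By Lemma \ref{lem_discrete}, this eigenspace is $\pi_k$-isotypic.

By uniqueness of $W_A$, we have $\widehat{\epsilon(v)}(A,n)=W_A(v)u_A(n)$, where $u_A\in L^2(\R)$ and $B_Au_A=\nu_k^2u_A$. On each half-line, $u_A$ is thus a multiple of $j_k(A,\cdot)$. By \eqref{eq_W} and \eqref{eq_equiv}, the ratio is invariant under $(A,n)\mapsto(A\cdot m,n\det m)$. The group $M(\R)$ is transitive on the forms with $D>0$, and the stabilizer contains elements of determinant $-1$. So the ratio is constant. It is non-zero by \eqref{eq_Planch} and Lemma \ref{lem_discrete}.
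\end{proof}

\subsection{Projection to weight $k$}

Fix $k\ge6$, and let $\mathrm{pr}$ denote the projection to the $\pi_k$-isotypic part of a unitary representation. Since $\Pi_\infty$ is dense in $\HH$, there is a $K_\infty$-map $v\mapsto\vp_v$ from the lowest type of $\pi_k$ to $\Pi_\infty$ such that $\mathrm{pr}\,\vp_v=\epsilon(v)$, with $\epsilon$ as in Lemma \ref{lem_occurs}. For $\vp\in\otimes_p\Pi_p$, the map $v\mapsto\mathrm{pr}\,\Theta_{\vp_v\otimes\vp}$ extends to a cusp form $F(\vp)$ of weight $k$. The map $\vp\mapsto F(\vp)$ commutes with $G(\Q_p)$ for all $p$.

\begin{prop}\label{prop_proj}
Let $D>0$, and let $\vp=\otimes\vp_p$ with $\vp_p\in\Pi_p^c$ for some $p$. Assume that $\mathsf s(n)=\prod_p\hat\vp_p(A,n)$ is supported in a lattice of $\Q$ and is $O(|n|)$. Then
\[
a_A(F(\vp))=\sum_{n\in\Q^\times}\mathsf s(n)\,j_k(A,n).
\]
\end{prop}

\begin{proof}
Put $\Theta=\Theta_{\vp_v\otimes\vp}$, and write $\Theta_A$ for the integral in Lemma \ref{lem_Fourier}. By Lemma \ref{lem_top}, the resolvent $\mathsf R_\nu=(\nu^2-\Delta)^{-1}$ can be applied to $\Theta$ and to $\vp_v$ when $\operatorname{Re}\nu>\nu_k$. The results are smooth vectors that depend holomorphically on $\nu$. Put $u_\nu=\widehat{\mathsf R_\nu\vp_v}(A,\cdot)$. We claim that
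\begin{equation}\label{eq_res}
(\mathsf R_\nu\Theta)_A=\sum_n\mathsf s(n)\,u_\nu(n).
\end{equation}

On a fixed $K_\infty$-type, $\Delta$ differs by a constant from a Laplacian on $G(\R)$. So $e^{t\Delta}$ is convolution with a multiple of the heat kernel. It preserves $\Pi_\infty$, and each continuous seminorm of $e^{t\Delta}\vp_v$ grows at most exponentially in $t$ \cite{Ro}. Apply Lemma \ref{lem_Fourier} to $e^{t\Delta}\vp_v\otimes\vp$ and integrate against $e^{-t\nu^2}dt$. By Lemma \ref{lem_germ}, this proves \eqref{eq_res} for large real $\nu$.

The function $u_\nu\in L^2(\R)$ solves $(\nu^2-B_A)u_\nu=\hat\vp_v(A,\cdot)$. At infinity the right side decreases rapidly, and the homogeneous solutions behave like $|n|^{-1/2\pm\nu}$. Variation of constants gives
\[
|u_\nu(n)|\ll(1+\|u_\nu\|)\,|n|^{-1/2-\operatorname{Re}\nu},
\]
uniformly for $n$ bounded away from $0$ and $\nu$ in compact subsets of $\operatorname{Re}\nu>0$. So the series in \eqref{eq_res} is holomorphic for $\operatorname{Re}\nu>\nu_k$, and \eqref{eq_res} holds there.

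Finally, let $\nu$ decrease to $\nu_k$. By Lemma \ref{lem_top}, $(\nu^2-\nu_k^2)\mathsf R_\nu$ tends to $\mathrm{pr}$ on $\Theta$ and on $\vp_v$, in the topology of smooth vectors. The same bound lets us pass to the limit termwise. We get $a_A(F(\vp))W_A(v)=W_A(v)\sum_n\mathsf s(n)j_k(A,n)$, and $W_A(v)\ne0$ for some $v$.
\end{proof}

\section{Gross's conjecture}

We can now state and prove the main theorem.

\begin{thm}\label{thm_main}
Let $f\in S_{2k}(\SL_2(\Z))$ be a normalized Hecke eigenform. There is a unique cusp form $F_f$ on $G_2$, of weight $k$ and level one, with the following two properties.
\begin{enumerate}[(i)]
\item For every prime $p$, the spherical Hecke algebra of $G(\Q_p)$ acts on $F_f$ through the character whose standard $L$-factor is the factor at $p$ of \textup{(1)}.
\item For every maximal $A$ with $D>0$ we have $a_A(F_f)=P_A(f)$. In particular $a_A(F_f)$ is real, and
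\[
a_A(F_f)^2=L(\tfrac12,f\otimes V_E)\,D^{k-1/2}.
\]
\end{enumerate}
The form $F_f$ is non-zero if and only if $L(\frac12,f\otimes V_E)\ne0$ for some totally real \'etale cubic algebra $E$.
\end{thm}

Note that $k\ge6$, and that the second sentence of (ii) is Proposition \ref{prop_Wald}. Let $S\supset S_0$ be a finite set of primes, so large that the eigenforms in $S_{2k}(\SL_2(\Z))$ are distinguished by their eigenvalues at $S$. Call a maximal $A$ with $D>0$ \emph{good for $S$} if $a\ne0$ and $S$ contains the primes dividing $aHD$. The proof has three steps.
\begin{enumerate}[1)]
\item We compare Fourier coefficients on $G_2$ and on $\PGL_2$ for a family of test vectors at $S$.
\item We isolate $f$. This gives a form that satisfies (i) at $S$, and (ii) for all $A$ that are good for $S$.
\item We let $S$ grow, and prove uniqueness.
\end{enumerate}

\subsection{Comparison}

Let $\mathcal R=\C[Y_p^{\pm1}:p\in S]$. We use the subscript $S$ for tensor products over $p\in S$, and we complete vectors by $\vp_p^\circ$ or $\Phi_p^\circ$ outside $S$. For $h\in\mathcal R$ put
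\[
F_h=F(\iota_S(h\,\ee_S)),\qquad F_h^\circ=F(\iota_S(h\,\ee_S^\circ)).
\]
The forms $F_h$ have a fixed level, and the forms $F^\circ_h$ have level one. So they lie in a finite-dimensional space, which is killed by an ideal of finite codimension in the Bernstein center at $S$. This center acts on $\mathbb I_S$ through a homomorphism to $\mathcal R$, and $\mathcal R$ is finite over the image. Hence $h\mapsto F_h$ and $h\mapsto F_h^\circ$ vanish on an ideal $\mathfrak a\subset\mathcal R$ of finite codimension.

Let $Y_p$ act by $\UU_p^{-1}$ on the cusp forms of weight $2k$ for $\Gamma_0(\prod_{p\in S}p)$. After shrinking $\mathfrak a$, we may assume that it kills this space too.

\begin{prop}\label{prop_compare}
If $A$ is good for $S$, then $a_A(F_h)=C_kD^{\nu_k}\,c_1(h\cdot f_{\Phi_{S,0}})$ for all $h\in\mathcal R$.
\end{prop}

\begin{proof}
First let $h=\prod Y_p^{-r_p}$ with all $r_p$ large. The coefficient $a_A(F(\vp))$ depends only on the images of the $\vp_p$ in $(\Pi_p)_{N,\psi_A}$. By Lemma \ref{lem_iota}, we may therefore use vectors $\vp_p\in\Pi_p^c$ with $\hat\vp_p(A,\cdot)=\mathbf 1_{-r_p}$ for $p\in S$. By \eqref{eq_Phir}, this function is also the orbital integral of $\UU_p^{r_p}\Phi_{p,0}$. Outside $S$ the local factors agree by Proposition \ref{prop_FL}. Their product is supported in a lattice and bounded by a divisor function. The identity now follows from Proposition \ref{prop_proj} and \eqref{eq_c1}.

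Both sides are linear forms on $\mathcal R/\mathfrak a$. In a finite-dimensional algebra, the inverse of a unit is a polynomial in that unit. So the monomials just considered span $\mathcal R/\mathfrak a$.
\end{proof}

\subsection{Isolating an eigenform}

Put
\[
\kappa_0=\prod_{p\in S}(1-Y_p^6)^2,\qquad\kappa=\kappa_0\prod_{p\in S}(1-Y_p/p)(1-Y_p^3).
\]
These do not depend on $A$. By \eqref{eq_Euler}, $\kappa$ is divisible by $\prod_p\mathcal E_p(Y_p)$. Apply Proposition \ref{prop_compare} to
\[
h\,\kappa_0\prod_p\mathcal J_p(Y_p)=h\cdot\frac{\kappa}{\prod_p\mathcal E_p(Y_p)}\cdot\prod_p(1-Y_p^2).
\]
Using \eqref{eq_sphI} on the left and Lemma \ref{lem_tree} on the right, we obtain
\begin{equation}\label{eq_level1}
a_A(F^\circ_{h\kappa_0})=C_kD^{\nu_k}\,c_1(h\kappa\cdot f_A)=C_kC_k'\sum_g\frac{c_1(h\kappa\cdot g)}{\langle g,g\rangle}\,P_A(g).
\end{equation}
Here $g$ runs over the normalized eigenforms of level one, and the second equality is Proposition \ref{prop_Wald}.

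Let $\alpha_p(g)^{\pm1}$ be the Satake parameters of $g$; they have absolute value $1$. The eigenvalues of $\UU_p$ on $\mathcal R\cdot g$ are among $p^{1/2}\alpha_p(g)^{\pm1}$. So this module is supported on the finite set $\Sigma_g$ of points with $Y_p=p^{-1/2}\alpha_p(g)^{\pm1}$ for all $p\in S$. The sets $\Sigma_g$ are disjoint, and $\kappa$ does not vanish on them. Since $c_1(f)=1$, we can choose $h$ whose image in $\mathcal R/\mathfrak a$ is supported on $\Sigma_f$, and such that
\[
C_kC_k'\,c_1(h\kappa\cdot f)=\langle f,f\rangle .
\]
By \eqref{eq_level1}, the form $F=F^\circ_{h\kappa_0}$ satisfies (ii) for all $A$ that are good for $S$.

At a point of $\Sigma_f$, the fiber of $\mathbb I_p$ is unitarily induced from $\mu_p^{\pm1}\circ\det$, where $\mu_p$ is the unramified character with $\mu_p(p)=\alpha_p(f)$. Its Satake parameter has the eigenvalues $1$, $\alpha_p(f)^{\pm2}$ and $\alpha_p(f)^{\pm1}p^{\pm1/2}$ on $V_7$, as in (1). So for $p\in S$ the form $F$ lies in the generalized eigenspace of the character in (i). The Hecke algebra acts semisimply on cusp forms, so (i) holds at $S$.

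\subsection{End of the proof}

Consider the cusp forms of weight $k$ and level one that satisfy (i) at $S$, and (ii) for all $A$ that are good for $S$. We have shown that they form a non-empty affine subspace of a finite-dimensional space. These subspaces decrease as $S$ grows, so they have a common point $F_f$. Every maximal $A$ with $D>0$ and $a\ne0$ is good for some $S$. If $a=0$, we replace $A$ by an $\SL_2(\Z)$-equivalent form. This changes neither $a_A(F_f)$ nor the trivial character $\chi_A$. This proves existence.

Suppose that $F\ne0$ has weight $k$ and level one and satisfies (i). At each prime it generates a quotient of the fiber of $\mathbb I_p$ at $Y=p^{-1/2}\alpha_p(f)$. Some coefficient $a_A(F)$ with $D>0$ is non-zero \cite{GGS}, and $A$ is $M(\Q)$-conjugate to a maximal form $A_0$. So the Fourier coefficient at $A_0$ is a non-zero functional on the representation generated by $F$. Since $\mathcal J_p(Y)$ has no zeros on $|Y|=p^{-1/2}$, \eqref{eq_sphI} shows that the spherical vector spans the $(N,\psi_{A_0})$-coinvariants at every prime. Hence $a_{A_0}(F)\ne0$.

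Thus a form that satisfies (i) is determined by its coefficients at maximal $A$. This proves the uniqueness and the last assertion of Theorem \ref{thm_main}. \qed

\begin{rem}
For $E=\Q^3$ we have $a_A(F_f)=i^kL(\frac12,f)$. So $F_f\ne0$ whenever $L(\frac12,f)\ne0$, and then $F_f$ generates the cuspidal representation predicted by Arthur. If $k$ is odd, the coefficient at a maximal $A$ can be non-zero only when $E$ is a field. For the form of weight $12$ and $E=\Q\times\Q(\sqrt5)$, formula (3) gives $120$ times the coefficient at $\Q^3$, in agreement with \cite{Po2}.
\end{rem}

\end{document}
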